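\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\tr}{{\rm tr}\,}
\title{Signatures of surface bundles and finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

\begin{abstract}
\noindent Using generating sets for the groups $L_2(q)$, we construct surface bundles over surfaces, of every sufficiently large fibre genus, whose ratio of signature to Euler characteristic is asymptotically at least $5/18$. This improves on the ratio $2/9$ obtained by Catanese and Rollenske. We also answer a question of LeBrun by showing that the slopes of Kodaira fibrations are bounded away from $3$.
\end{abstract}

\noindent{\bf Running head:} Surface bundles

\section{Introduction}

Kodaira~\cite{Kod} and Atiyah~\cite{Ati} discovered that a surface bundle over a surface can have non-zero signature, although its base and fibre do not. Since then topologists and algebraic geometers have tried to find out how large this signature can be. The best examples have come from finite groups acting on algebraic curves, and here we use the groups $L_2(q)=PSL_2(q)$ to obtain better ones.

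By a {\sl surface bundle\/} we mean a closed oriented $4$-manifold $E$ such that
\begin{description}
\item[\rm(a)] $E$ is the total space of a smooth oriented fibre bundle;
\item[\rm(b)] the fibre and the base are closed connected oriented surfaces, of genera $f\geq 2$ and $b\geq 2$.
\end{description}
It has Euler characteristic $e(E)=4(f-1)(b-1)$, signature $\sigma(E)$, and {\sl slope\/}
\[\nu(E)=2+\frac{3\sigma(E)}{e(E)},\]
which is the ratio $c_1^2/c_2$ for any almost complex structure on $E$. If the projection is a holomorphic submersion whose fibres are not all isomorphic, then $E$ is a {\sl Kodaira fibration}. The following facts are known:
\begin{description}
\item[\rm(1)] every surface bundle has $\nu\leq 7/2$, by a theorem of Kotschick~\cite{Kot98}, and Hamenst\"adt~\cite{Ham} has announced that $\nu\leq 3$;
\item[\rm(2)] every Kodaira fibration has $2<\nu<3$, the strict upper bound being due to Liu~\cite{Liu};
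\item[\rm(3)] there are Kodaira fibrations with $\nu=8/3$, that is, with $\sigma/e=2/9$, constructed by Catanese and Rollenske~\cite{CR}.
\end{description}

As far as we know, no surface bundle of slope greater than $8/3$, holomorphic or otherwise, has been found since~\cite{CR}. The matter is closely related to Mess's problem~\cite[Problem~2.18]{Kir} of finding the least base genus $b(f,n)$ of a bundle with fibre genus $f\geq 3$ and signature $4n$. The limit $G_f=\lim_{n\to\infty}b(f,n)/n$ exists~\cite{EKKOS}, and upper bounds for it were obtained in~\cite{BD, CR, EKKOS}. Fact~(1) gives $(f-1)G_f\geq 2$, while (3) gives $(f-1)G_f\leq 9/2$ for infinitely many $f$. There are two natural questions here, the second due to LeBrun (see~\cite{CR}, and~\cite{Cat} for a survey):

\medskip

\centerline{\sl Can a surface bundle have slope greater than $8/3$?}

\smallskip

\centerline{\sl Are the slopes of Kodaira fibrations effectively bounded away from $3$?}

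\medskip

\noindent We will show that in both cases the answer is yes. For every sufficiently large $f$ there is a surface bundle of fibre genus $f$ and slope at least $17/6-O(f^{-1/6}\log f)$, so that $\limsup\,(f-1)G_f\leq 18/5$ (Theorem~5.3). On the other hand, every Kodaira fibration has slope at most $3-1/75$ (Theorem~6.3). We do not determine the supremum of the slopes in either case, and we do not claim that our bundles are holomorphic.

One step of our construction adapts the method by which Fuertes and Jones~\cite{FJ} found strongly real Beauville structures on $L_2(q)$. They choose two matrices inverted by a common involution, control the orders of a triple of elements through their traces, and deduce generation from Dickson's list of subgroups. Their aim is to make two sets of orders coprime. Ours is to make three orders large on average along a whole braid orbit, while a fourth stays equal to $3$. This gives a family of curves with large signature and very few nodes, and the nodes can then be removed at a small cost.

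Several of the other ingredients have appeared before. The families in \S 3 come from Teichm\"uller curves, and the formulae for their invariants are of the kind found by Chen~\cite{Che} and by Eskin, Kontsevich and Zorich~\cite{EKZ}. The scarcity of nodes in families of covers of large genus was observed in~\cite{Che, HMo}. The exchange of singular fibres for commutators is due to Endo, Korkmaz, Kotschick, Ozbagci and Stipsicz~\cite{EKKOS}, and the use of many disjoint subsurfaces to reduce commutator length goes back to Kotschick~\cite{Kot04}. The argument in \S 6 is analytic, and is independent of the earlier sections.

\section{Quadruples in $L_2(q)$}

Throughout this section $G=L_2(q)$, where $q>5$ is a prime with $q\equiv\pm 5$ mod~$(12)$. Element orders in $G$ divide $q$ or $(q\pm 1)/2$, so none is equal to $6$. By quadratic reciprocity, $3$ is a non-square in $F_q$. The order $|g|$ of an element $g\neq 1$ depends only on its trace $\pm c$; it is $2$ if and only if $c=0$, and $3$ if and only if $c=\pm 1$. We need the following case of Dickson's classification~\cite[\S II.8]{Hup}:

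\begin{prop}
Each proper subgroup of $G$ is contained in the stabiliser of a point of ${\bf P}^1(F_q)$, in a dihedral group, or in a group isomorphic to $A_4$, $S_4$ or $A_5$. \hfill$\square$
\end{prop}

Let $\cal Q$ be the set of quadruples $(g_1,g_2,g_3,g_4)$ in $G$ with orders $(2,2,2,3)$ and with $g_1g_2g_3g_4=1$. Each of them gives a triple $(g_1g_2,\,g_2g_3,\,g_3g_1)$ with product $1$, whose first two terms are inverted by $g_2$. These are triples of the kind used in~\cite[\S 3]{FJ}.

\begin{lemma}
A quadruple in $\cal Q$ with $|g_1g_2|>5$ generates $G$.
\end{lemma}

\noindent{\sl Proof.} The groups $A_4$, $S_4$ and $A_5$ have no elements of order greater than $5$. A point stabiliser is an extension of $C_q$ by a cyclic group, so in it a product of three involutions has order dividing $2q$, whereas $|g_4|=3$. In a dihedral group $g_1$ and $g_2$ would have to be reflections. If $g_3$ were also a reflection then $g_4$ would be one. Otherwise $g_3$ would be central, and $g_3g_4$ would have order $6$. Both are impossible, so Proposition~2.1 gives the result. \hfill$\square$

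\medskip

The braid group on three strings acts on the quadruples with product $1$ in any group. Its generators fix $g_4$, and send $(g_1,g_2,g_3)$ to
\[(g_1g_2g_1^{-1},\,g_1,\,g_3)\qquad{\rm and}\qquad(g_1,\,g_2g_3g_2^{-1},\,g_2).\]
By a {\sl braid orbit\/} we mean an orbit of the pure braid group. The subgroup generated by a quadruple is constant on each braid orbit, as is the conjugacy class of each $g_i$.

\begin{thm}
If $q$ is sufficiently large then $\cal Q$ contains a braid orbit $\cal O$, consisting of quadruples which generate $G$, on which the mean value of
\begin{equation}
|g_1g_2|^{-2}+|g_2g_3|^{-2}+|g_3g_1|^{-2}
\end{equation}
is at most $15q^{-1}\log q$.
\end{thm}

\noindent{\sl Proof.} Let $W$ be the $3$-dimensional space of $2\times 2$ matrices of trace $0$ over $F_q$. The determinant is a non-degenerate quadratic form on $W$, with polar form $-\tr XY$. Let $J=W\cap SL_2(q)$, so that $|J|=q^2\pm q$. The form does not vanish identically on any $2$-dimensional subspace, so each affine plane in $W$ contains at most $2q$ elements of $J$.

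Let $\cal T$ be the set of triples $(X_1,X_2,X_3)\in J^3$ with $\tr X_1X_2X_3=1$. Taking images in $G$ gives a $4$-to-$1$ map from $\cal T$ onto $\cal Q$, so we may compute mean values on $\cal T$.

Fix $X_1\in J$. For each $c\in F_q$ there are at most $2q$ choices of $X_2$ with $\tr X_1X_2=c$. Given such a choice, put
\[Y=X_1X_2-\frac{c}{2}I\in W,\]
so that the condition on $X_3$ becomes $\tr YX_3=1$. This has no solutions if $Y=0$, and at most $2q$ solutions in $J$ otherwise. Thus each value of $c$ arises from at most $4q^2$ pairs $(X_2,X_3)$.

Now suppose that $c\neq\pm 2$, as happens for at least $q^2-5q$ choices of $X_2$. The matrix $Y$ is orthogonal to $X_1$ and $X_2$, and $\det Y=1-c^2/4\neq 0$, so these three matrices form a basis of $W$. Writing $X_3=\alpha X_1+\beta X_2+\gamma Y$, we find that the conditions $\tr YX_3=1$ and $\det X_3=1$ are equivalent to
\[\gamma=\frac{2}{c^2-4}\qquad{\rm and}\qquad\alpha^2-c\alpha\beta+\beta^2=\frac{c^2-3}{c^2-4}.\]
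In the second equation the binary form is non-degenerate, and the right-hand side is non-zero since $3$ is a non-square. It therefore has $q\pm 1$ solutions, so there are at least $q(q-5)(q-1)$ pairs $(X_2,X_3)$ altogether. It follows that for $q\geq 31$ the proportion of $\cal T$ with a given value of $c$ is at most
\[\frac{4q}{(q-5)(q-1)}\leq\frac{5}{q}.\]

We have $g_1\neq g_2$, since otherwise $g_3g_4=1$, so $n=|g_1g_2|$ satisfies $2\leq n\leq q$. Each such $n$ arises from at most $n$ values of $c$. Indeed, if $n=q$ then $c=\pm 2$, and otherwise $c=\lambda+\lambda^{-1}$ where $\lambda^2$ is a primitive $n$th root of unity. The mean value of $|g_1g_2|^{-2}$ is therefore at most
\[\frac{5}{q}\sum_{n=2}^q\frac{1}{n}\leq\frac{5\log q}{q}.\]
Since $\cal T$ is invariant under cyclic permutations, the same applies to the other two terms in (1). Some braid orbit $\cal O$ therefore has the required mean value. If $15q^{-1}\log q<1/25$ then some member of $\cal O$ has $|g_1g_2|>5$. This member generates $G$ by Lemma~2.2, and hence so do all the others. \hfill$\square$

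\medskip

\noindent{\bf Example 2A.} When $q=17$ the matrices
\[X_1=\Big(\,\begin{matrix}4&0\cr 0&-4\end{matrix}\,\Big),\quad
X_2=\Big(\,\begin{matrix}-4&1\cr 0&4\end{matrix}\,\Big)\quad{\rm and}\quad
X_3=\Big(\,\begin{matrix}0&-4\cr -4&0\end{matrix}\,\Big)\]
form a triple in $\cal T$. The products $X_1X_2$, $X_2X_3$ and $X_3X_1$ have traces $2$, $-4$ and $0$, and their images have orders $17$, $9$ and $2$. The corresponding quadruple generates $L_2(17)$.

\section{Families of curves}

By a {\sl nodal fibration\/} we mean a holomorphic map $X\to B$ from a smooth compact surface onto a smooth curve, whose fibres are connected and reduced, with only nodes as singularities. Let $f$ and $b$ be the genera of the general fibre and of $B$. Let $\delta$ be the total number of nodes, and let $\kappa=K_{X/B}^2$. Then
\[K_X^2=\kappa+8(f-1)(b-1)\qquad{\rm and}\qquad e(X)=4(f-1)(b-1)+\delta,\]
so the signature theorem gives
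\begin{equation}
3\sigma(X)=K_X^2-2e(X)=\kappa-2\delta.
\end{equation}

If $g$ is a permutation with cycles of lengths $l_1,\ldots,l_m$, including those of length $1$, we define
\[h(g)=l_1^{-1}+\cdots+l_m^{-1}.\]
Let $\cal O$ be a braid orbit of quadruples $(g_i)$ in $S_d$ which have product $1$ and generate a transitive group. Its members describe connected coverings $C\to{\bf P}^1({\bf C})$ of degree $d$, branched over at most four points, all of the same genus $f$; we assume that $f\geq 2$. Let $\eta({\cal O})$ denote the mean value on $\cal O$ of
\[h(g_1g_2)+h(g_2g_3)+h(g_3g_1).\]
A {\sl pairing loop\/} is a simple closed curve in ${\bf P}^1({\bf C})$ which divides the four points into two pairs.

\begin{prop}
There is a nodal fibration $X\to B$ of fibre genus $f$, with smooth fibres over a subset $B^\circ\subset B$ which is an unramified covering of ${\bf P}^1({\bf C})\setminus\{0,1,\infty\}$ of finite degree $D$, such that
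\[\kappa=D\Bigl(d-\sum_{i=1}^4h(g_i)\Bigr)\qquad{\it and}\qquad\delta=D\,\eta({\cal O}).\]
Each vanishing cycle is isotopic to a component of the inverse image of a pairing loop, in one of the coverings described by $\cal O$.
\end{prop}

\noindent{\sl Proof.} The universal stable $4$-pointed rational curve is the plane blown up at four general points, fibred over ${\bf P}^1({\bf C})$ by the conics through them. We place its three singular fibres over $0$, $1$ and $\infty$. The marked sections are the four exceptional curves, each of self-intersection $-1$. The sum of these sections and the relative canonical class is the class of a line.

We use the properness of the space of admissible coverings (\cite[\S 4]{HMu}, see also~\cite{ACV}), in the following form. The coverings described by $\cal O$ fit into a family over some connected finite unramified covering $B^\circ$ of ${\bf P}^1({\bf C})\setminus\{0,1,\infty\}$. If $B^\circ$ is chosen to be sufficiently ramified at its punctures, this family extends over the smooth completion $B$ to a family of admissible coverings $\varphi:X'\to Z$, where $Z\to B$ is the pull-back of the universal curve. This means that $X'\to B$ is a family of nodal curves, and that away from the nodes $\varphi$ is branched only along the marked sections $\Sigma_1,\ldots,\Sigma_4$, with constant ramification indices. Over a node $uv=t^m$ of $Z$, there is one node of $X'$ for each cycle of the monodromy around the pairing loop which is being contracted. If this cycle has length $l$ then the node has the form
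\begin{equation}
u'v'=t^{m/l},\qquad{\rm where}\quad u=u'^{\,l}\quad{\rm and}\quad v=v'^{\,l}.
\end{equation}
Let $X$ be the minimal resolution of $X'$. It replaces the node (3) with a chain containing $m/l$ nodes, which have parallel vanishing cycles, and it does not change $\kappa$. This proves the last assertion.

Let $L=K_{Z/B}+\Sigma_1+\cdots+\Sigma_4$. The description of the universal curve gives
\[L^2=D,\qquad L\cdot\Sigma_i=0\qquad{\rm and}\qquad\Sigma_i^2=-D.\]
Let $R$ be the reduced inverse image of $\Sigma_1\cup\cdots\cup\Sigma_4$, a disjoint union of smooth curves. The local descriptions of $\varphi$ show that $K_{X'/B}+R=\varphi^*L$. If a component $R_0$ of $R$ has degree $a$ over $\Sigma_i$ and ramification index $l$, then $lR_0^2=\varphi^*\Sigma_i\cdot R_0=-aD$. This component accounts for $a$ cycles of $g_i$ of length $l$, so $R^2=-D\sum_ih(g_i)$. Since $\varphi^*L\cdot R=0$ we obtain $\kappa=dD+R^2$, as claimed.

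The fundamental group of ${\bf P}^1({\bf C})\setminus\{0,1,\infty\}$ is the pure braid group modulo its centre. It acts transitively on the $D$ points of $B^\circ$ over a base point, and these map equivariantly onto the conjugacy classes of quadruples in $\cal O$. Each class therefore occurs equally often. Consider the value $0$, $1$ or $\infty$ at which the points $i$ and $j$ collide, where $i<j\leq 3$. The points of $B$ above it correspond to the cycles of the local monodromy on these $D$ points, and a cycle of length $m$ gives a node $uv=t^m$ of $Z$. By (3) the corresponding fibre of $X$ has $m\,h(g_ig_j)$ nodes, where $h(g_ig_j)$ is evaluated at any point of the cycle. Summing over the cycles, and then over the three values, we obtain $\delta=D\,\eta({\cal O})$. \hfill$\square$

\medskip

\noindent{\bf Example 3A.} In the regular representation of a group of order $d$ we have $h(g)=d/|g|^2$. A generating quadruple with orders $(2,2,2,r)$, where $r\geq 3$, therefore gives
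\[2f-2=d\Bigl(\frac12-\frac1r\Bigr)\qquad{\rm and}\qquad\frac{\kappa}{D}=d\Bigl(\frac14-\frac1{r^2}\Bigr)=\Bigl(\frac12+\frac1r\Bigr)(2f-2).\]
The factor $1/2+1/r$ is greatest when $r=3$, and this explains our choice of $\cal Q$.

\medskip

Let us call $\cal O$ {\sl non-separating\/} if, in each of the coverings it describes, every component of the inverse image of every pairing loop is a non-separating curve.

\begin{prop}
In the regular representation of $G=L_2(q)$, the orbit $\cal O$ in Theorem~2.3 is non-separating. Its coverings have genus $f_0=1+q(q^2-1)/24$, and
\[|G|-\sum_{i=1}^4h(g_i)=\frac56(2f_0-2),\qquad\eta({\cal O})\leq\frac{90\log q}{q}(2f_0-2).\]
\end{prop}

\noindent{\sl Proof.} Example~3A gives $2f_0-2=|G|/6$ and the first formula, and Theorem~2.3 then gives the second.

A pairing loop bounds two discs. Over one of them the monodromy group is generated by two involutions, which are distinct as in the proof of Theorem~2.3. Over the other it is generated by elements of orders $2$ and $3$, which do not commute since $G$ has no elements of order $6$. Neither group is cyclic, so each component of the inverse image of either disc has at least two boundary curves.

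Form the graph whose vertices are these components and whose edges are the boundary curves. It is finite, with all valencies at least $2$, so it contains a circuit. Since $G$ permutes the edges transitively, every edge lies on a circuit. Hence none of the curves separates. \hfill$\square$

\section{Lifting to other genera}

The genera $f_0$ in Proposition~3.2 form a rather thin set. We can reach all large genera by passing to coverings of the fibres.

\begin{lemma}
Let $\cal O$ and ${\cal O}'$ be the braid orbits of a covering $C\to{\bf P}^1({\bf C})$ and of a composite covering $C'\to C\to{\bf P}^1({\bf C})$, both branched over the same four points, where $C'$ is connected and $C'\to C$ has degree $k$. Then $h(g_i')\leq k\,h(g_i)$ for each $i$, and $\eta({\cal O}')\leq k\,\eta({\cal O})$. If $\cal O$ is non-separating then so is ${\cal O}'$.
\end{lemma}

\noindent{\sl Proof.} The monodromy group of the composite covering preserves a system of blocks of size $k$. Passing to the action on blocks gives a braid-equivariant map from ${\cal O}'$ onto $\cal O$, whose fibres all have the same size. Above a cycle of length $l$ on the blocks there are at most $k$ cycles, each of length at least $l$. This proves both inequalities.

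Each covering described by ${\cal O}'$ factors through one described by $\cal O$. It is therefore sufficient to show that a component $\gamma'$ of the inverse image of a non-separating curve $\gamma\subset C$ is non-separating. Choose a simple closed curve $\alpha$ in $C$ which avoids the branch points and crosses $\gamma$ exactly once. Some component of its inverse image meets $\gamma'$, and it always crosses $\gamma'$ in the same direction. Thus $\gamma'$ has non-zero intersection number with a closed curve, so it does not separate. \hfill$\square$

\begin{thm}
For each sufficiently large $f$ there is a nodal fibration $X\to B$ of fibre genus $f$, with only non-separating vanishing cycles, such that
\[\frac{\kappa}{(2f-2)D}\geq\frac56\Bigl(1-\frac1q\Bigr)\qquad{\it and}\qquad\frac{\delta}{(2f-2)D}\leq\frac{90\log q}{q}\]
for some prime $q$ with $f^{1/6}\leq q\leq 2f^{1/6}$. Here $B^\circ$ and $D=-e(B^\circ)$ are as in Proposition~3.1.
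\end{thm}

\noindent{\sl Proof.} By the prime number theorem for arithmetic progressions there is a prime $q\equiv\pm5$ mod~$(12)$ in this interval. Let $C$ be one of the curves of genus $f_0$ in Proposition~3.2, and write
\[f-1=k(f_0-1)+j,\qquad 0\leq j<f_0-1.\]
Since $4(f_0-1)^2\leq q^6/144\leq f-1$, we have $k\geq 4(f_0-1)$. In particular $k\geq 4j$ and $k\geq q$.

Remove from $C$ one point lying over a branch point. The fundamental group of what remains is free on standard generators $a_1,b_1,\ldots,a_{f_0},b_{f_0}$, and we map it into $S_k$ as follows. On each of $j$ disjoint sets of four points, $a_1$ and $b_1$ act as $(1\,2)$ and $(1\,3)(2\,4)$ respectively, and they fix all other points. The generator $a_2$ acts as a $k$-cycle, and the remaining generators act trivially. This action is transitive, and a loop around the puncture acts as a product of $2j$ disjoint transpositions. It therefore defines a connected covering $C'\to C$ with Euler characteristic $-k(2f_0-2)-2j$, so that $C'$ has genus $f$.

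The composite $C'\to{\bf P}^1({\bf C})$ is branched over the original four points. Applying Proposition~3.1 to its braid orbit, and using Lemma~4.1 and Proposition~3.2, we obtain a nodal fibration with non-separating vanishing cycles and with
\[\frac{\kappa}{D}\geq\frac56\,k(2f_0-2)\qquad{\rm and}\qquad\frac{\delta}{D}\leq\frac{90\log q}{q}\,k(2f_0-2).\]
The result follows, since $k(f_0-1)/(f-1)$ lies between $1-1/k$ and $1$. \hfill$\square$

\section{Surface bundles}

We now remove the singular fibres. The essential point is that in large genus a power of a Dehn twist is a product of relatively few commutators.

\begin{lemma}
Let $f\geq 3$ and $r=\lfloor f/3\rfloor$, and let $T$ be the Dehn twist about a non-separating curve on a closed surface of genus $f$. For each $N\geq 0$ the mapping class $T^N$ is a product of at most $3N/r+4r$ commutators.
\end{lemma}

\noindent{\sl Proof.} A surface of genus $3$ with one boundary component contains a lantern whose seven curves are all non-separating~\cite[\S 5.1]{FM}. The lantern relation can be written as
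\[T_d=(T_xT_a^{-1})(T_yT_b^{-1})(T_zT_c^{-1}).\]
Any two non-separating twists are conjugate, so each bracket is a commutator in the mapping class group of this surface.

Choose $r$ disjoint subsurfaces of this type, and let $T_1,\ldots,T_r$ be the resulting twists $T_d$. They are all conjugate to $T$, so we may assume that $T=T_1$. Mapping classes supported in different subsurfaces commute, so $T_1\cdots T_r$ is again a product of three commutators. Now
\[T^{rn}=(T_1\cdots T_r)^n\prod_{i=2}^r(T_1^nT_i^{-n})\]
is a product of $3n+r-1$ commutators. If $N=rn+n'$ with $0\leq n'<r$, then the remaining factor $T^{n'}$ requires at most $3n'$ more. \hfill$\square$

\begin{prop}
Let $X\to B$ be a nodal fibration of fibre genus $f\geq 3$, with only non-separating vanishing cycles and with $\kappa>182\delta$. Suppose that its fibres are smooth over the complement $B^\circ$ of $s\geq 2$ points, and that $D=-e(B^\circ)>0$. Then for each $\varepsilon>0$ there is a surface bundle $E$ of fibre genus $f$ with
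\[\frac{3\sigma(E)}{e(E)}>\frac{\kappa-182\delta}{(2f-2)D+60\delta}-\varepsilon.\]
\end{prop}

\noindent{\sl Proof.} Let $N>s$ be a prime. Sending the loops around the $s$ punctures to $1,\ldots,1,1-s$ in ${\bf Z}/N{\bf Z}$ gives a cyclic covering $B_N\to B$, totally ramified at these points and unramified elsewhere. The minimal resolution $X_N$ of the pull-back of $X$ is a nodal fibration with invariants $N\kappa$ and $N\delta$, so $3\sigma(X_N)=N(\kappa-2\delta)$ by (2).

Remove from $X_N$ the inverse images of small discs around the $s$ points. The intersection form on each piece removed is negative semi-definite, since it is spanned by the components of a fibre. By Novikov additivity, what remains has signature at least $\sigma(X_N)$. It is a bundle over a bordered surface of Euler characteristic $-ND$.

Suppose that the $j$th of the corresponding fibres of $X$ has $\delta_j$ nodes. The monodromy around the $j$th boundary curve is then a product of the $N$th powers of $\delta_j$ commuting non-separating twists. By Lemma~5.1 it is a product of $\gamma_j\leq\delta_j(3N/r+4r)$ commutators. It therefore extends to a bundle $E_j$ over a surface of genus $\gamma_j$ with one boundary component. Gluing in these bundles gives a bundle $E$ over a closed surface, of genus $b$ with
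\[2b-2=ND+\sum_{j=1}^s(2\gamma_j-1).\]
In particular, $b\geq 2$ for large $N$.

The base of $E_j$ retracts onto a wedge of $2\gamma_j$ circles, so the second Betti number of $E_j$ is at most $4f\gamma_j+1$. This also bounds $|\sigma(E_j)|$. Since $f/r\leq 5$ we have $4f\sum_j\gamma_j\leq 60N\delta+O(1)$, where the error term is independent of $N$. Using Novikov additivity again, we obtain
\[3\sigma(E)\geq N(\kappa-182\delta)-O(1)\]
and
\[e(E)=(2f-2)(2b-2)\leq N\bigl((2f-2)D+60\delta\bigr)+O(1).\]
Now let $N\to\infty$. \hfill$\square$

\medskip

For the fibrations in Theorem~4.2 we have $\kappa>182\delta$ once $f$ is large, and the quotient in Proposition~5.2 is at least $5/6-O(q^{-1}\log q)$. Moreover, pulling back a bundle $E$ of positive signature along unramified coverings of its base shows that
\[G_f\leq\frac{4(b-1)}{\sigma(E)}=\frac{e(E)}{(f-1)\sigma(E)}.\]
Together these give our main result:

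\begin{thm}
There is an absolute constant $A$ such that for every sufficiently large $f$ there is a surface bundle $E$ of fibre genus $f$ with
\[\frac{\sigma(E)}{e(E)}>\frac{5}{18}-\frac{A\log f}{f^{1/6}}.\]
In particular, there are surface bundles of slope greater than $8/3$ for all sufficiently large fibre genera, the supremum of the slopes of surface bundles is at least $17/6$, and
\[\limsup_{f\to\infty}\,(f-1)G_f\leq\frac{18}{5}.\eqno\square\]
\end{thm}

\section{Kodaira fibrations}

We now turn to LeBrun's question. Like Liu~\cite{Liu}, we use a Schwarz lemma in Teichm\"uller space. The gain comes from the fact that the length of a holomorphic quadratic differential cannot be nearly constant. This phenomenon has been studied by Hedenmalm~\cite{Hed} under the name of geometric zero packing, and Lemma~6.2 gives an explicit version suited to our purpose.

Let $C$ be a compact Riemann surface of genus $f\geq 2$, with its metric of curvature $-1$ and area element $dA$. Let $Q$ be a non-zero holomorphic quadratic differential on $C$, and let $u$ be its pointwise length. If $Q=F(z)dz^2$ on the unit disc covering $C$, then $u=|F|(1-|z|^2)^2/4$. A Beltrami differential $\mu$ has Teichm\"uller and Weil--Petersson norms
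\[\|\mu\|_T=\sup_Q\frac{|\int_C\mu Q|}{\int_Cu\,dA}\qquad{\rm and}\qquad\|\mu\|_{WP}=\sup_Q\frac{|\int_C\mu Q|}{(\int_Cu^2\,dA)^{1/2}},\]
where $\int_C\mu Q$ is the integral of $\mu F$ with respect to Euclidean area in the coordinate $z$. In these normalisations the theorems of Royden~\cite{Roy} and Wolpert~\cite{Wol} take the following form:

\begin{prop}
Let $X\to B$ be a Kodaira fibration, and let $t=x+iy$ be the coordinate on the unit disc covering $B$. If $\mu_t$ represents the Kodaira--Spencer class of $\partial/\partial t$, then
\[\|\mu_t\|_T\leq\frac{1}{1-|t|^2}\qquad{\it and}\qquad\kappa=\frac{1}{\pi^2}\int\|\mu_t\|_{WP}^2\,dx\,dy,\]
where the integral is over a fundamental region for $B$. \hfill$\square$
\end{prop}

\begin{lemma}
If $\langle\,\cdot\,\rangle$ denotes the mean value over $C$ with respect to $dA$, then
\[\langle u\rangle^2\leq\frac{74}{75}\langle u^2\rangle.\]
\end{lemma}

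\noindent{\sl Proof.} Put $V=\langle(1-u)^2\rangle$. If we rescale $Q$ so that $\langle u\rangle=\langle u^2\rangle$, then $V=1-\langle u\rangle^2/\langle u^2\rangle$. It is therefore sufficient to show that $V\geq 1/75$. We will do this by estimating $\langle w^2|\nabla u|^2\rangle$ in two ways, where $w=\max(1-u,0)$.

For the lower bound, define $H(\tau)=\int_0^\tau s\max(1-s,0)^2\,ds$. Away from the zeros of $Q$ we have $\Delta\log u=-2$, and hence
\[{\rm div}\bigl(H(u)\nabla\log u\bigr)=w^2|\nabla u|^2-2H(u).\]
Since $H(u)=O(u^2)$, the zeros contribute no boundary terms when we integrate, so $\langle w^2|\nabla u|^2\rangle=2\langle H(u)\rangle$. Now $H(\tau)=1/12$ for $\tau\geq 1$, while for $0\leq\tau\leq 1$ we have
\[H(\tau)=\frac{1-(1-\tau)^3(1+3\tau)}{12}\qquad{\rm and}\qquad(1-\tau)(1+3\tau)\leq\frac43.\]
Thus $H(\tau)\geq 1/12-(1-\tau)^2/9$ for all $\tau\geq 0$, giving
\begin{equation}
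\langle w^2|\nabla u|^2\rangle\geq\frac16-\frac{2V}{9}.
\end{equation}

For the upper bound, let $\rho=1/\sqrt5$. Given a function $v$ on $C$ and a point $p$, let $Mv(p)$ be the mean of $v$ over the circle $|z|=\rho$, where the covering disc is centred at $p$. We have $(Mv)^2\leq M(v^2)$, and $M$ preserves mean values because the geodesic flow preserves Liouville measure. Hence $\langle(Mv)^2\rangle\leq\langle v^2\rangle$. If $Q(p)\neq 0$ then Cauchy's estimate gives
\[|\nabla u(p)|=\frac{|F'(0)|}{8}\leq K\,Mu(p),\qquad{\rm where}\quad K=\frac{1}{2\rho(1-\rho^2)^2}=\frac{25\sqrt5}{32}.\]
Since $Mu=1+M(u-1)$ and $0\leq w\leq 1$, it follows that
\[w|\nabla u|\leq K\bigl(w+|M(u-1)|\bigr).\]
Each of the two terms in the bracket has mean square at most $V$, so
\begin{equation}
\langle w^2|\nabla u|^2\rangle\leq 4K^2V=\frac{3125}{256}V.
\end{equation}
As $3125/256+2/9<25/2$, inequalities (4) and (5) give $V>1/75$. \hfill$\square$

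\begin{thm}
Every Kodaira fibration has slope at most $3-1/75$.
\end{thm}

\noindent{\sl Proof.} Each fibre has area $4\pi(f-1)$, so Lemma~6.2 implies that
\[\|\mu_t\|_{WP}^2\leq\frac{74}{75}\cdot4\pi(f-1)\,\|\mu_t\|_T^2.\]
The base has area $4\pi(b-1)$, so the integral of $(1-|t|^2)^{-2}$ over a fundamental region is $\pi(b-1)$. Proposition~6.1 now gives
\[\kappa\leq\frac{74}{75}\cdot4(f-1)(b-1)=\frac{74}{75}\,e(X).\]
There are no nodes, so $3\sigma(X)=\kappa$ by (2), and hence $\nu(X)\leq 2+74/75$. \hfill$\square$

\medskip

The constant in Lemma~6.2 is not best possible, and we have not reached the figure $2.91$ mentioned in~\cite{CR} in connection with LeBrun's question. The surgery in Proposition~5.2 is not holomorphic, so it also remains open whether a Kodaira fibration can have slope greater than $8/3$. Theorem~5.3 suggests a further question:

\medskip

\centerline{\sl Is $17/6$ the supremum of the slopes of surface bundles?}

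\begin{thebibliography}{99}

\bibitem{ACV} D.~Abramovich, A.~Corti and A.~Vistoli, Twisted bundles and admissible covers, {\sl Comm.\ Algebra\/} 31 (2003), 3547--3618.

\bibitem{Ati} M.~F.~Atiyah, The signature of fibre-bundles, in {\sl Global Analysis}, Univ.\ Tokyo Press, 1969, 73--84.

\bibitem{BD} J.~Bryan and R.~Donagi, Surface bundles over surfaces of small genus, {\sl Geom.\ Topol.} 6 (2002), 59--67.

\bibitem{Cat} F.~Catanese, Kodaira fibrations and beyond: methods for moduli theory, {\sl Jpn.\ J.\ Math.} 12 (2017), 91--174.

\bibitem{CR} F.~Catanese and S.~Rollenske, Double Kodaira fibrations, {\sl J.\ Reine Angew.\ Math.} 628 (2009), 205--233.

\bibitem{Che} D.~Chen, Square-tiled surfaces and rigid curves on moduli spaces, {\sl Adv.\ Math.} 228 (2011), 1135--1162.

\bibitem{EKKOS} H.~Endo, M.~Korkmaz, D.~Kotschick, B.~Ozbagci and A.~Stipsicz, Commutators, Lefschetz fibrations and the signatures of surface bundles, {\sl Topology\/} 41 (2002), 961--977.

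\bibitem{EKZ} A.~Eskin, M.~Kontsevich and A.~Zorich, Sum of Lyapunov exponents of the Hodge bundle with respect to the Teichm\"uller geodesic flow, {\sl Publ.\ Math.\ IH\'ES\/} 120 (2014), 207--333.

\bibitem{FM} B.~Farb and D.~Margalit, {\sl A Primer on Mapping Class Groups}, Princeton Univ.\ Press, 2012.

\bibitem{FJ} Y.~Fuertes and G.~A.~Jones, Beauville surfaces and finite groups, {\sl J.\ Algebra\/} 340 (2011), 13--27.

\bibitem{Ham} U.~Hamenst\"adt, Signatures of surface bundles and Milnor Wood inequalities, arXiv:1206.0263.

\bibitem{HMo} J.~Harris and I.~Morrison, Slopes of effective divisors on the moduli space of stable curves, {\sl Invent.\ Math.} 99 (1990), 321--355.

\bibitem{HMu} J.~Harris and D.~Mumford, On the Kodaira dimension of the moduli space of curves, {\sl Invent.\ Math.} 67 (1982), 23--86.

\bibitem{Hed} H.~Hedenmalm, Bloch functions, asymptotic variance, and geometric zero packing, {\sl Amer.\ J.\ Math.} 142 (2020), 267--321.

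\bibitem{Hup} B.~Huppert, {\sl Endliche Gruppen I}, Springer, 1967.

\bibitem{Kir} R.~Kirby, Problems in low-dimensional topology, in {\sl Geometric Topology}, AMS/IP Stud.\ Adv.\ Math.\ 2.2, 1997, 35--473.

\bibitem{Kod} K.~Kodaira, A certain type of irregular algebraic surfaces, {\sl J.\ Analyse Math.} 19 (1967), 207--215.

\bibitem{Kot98} D.~Kotschick, Signatures, monopoles and mapping class groups, {\sl Math.\ Res.\ Lett.} 5 (1998), 227--234.

\bibitem{Kot04} D.~Kotschick, Quasi-homomorphisms and stable lengths in mapping class groups, {\sl Proc.\ Amer.\ Math.\ Soc.} 132 (2004), 3167--3175.

\bibitem{Liu} K.~Liu, Geometric height inequalities, {\sl Math.\ Res.\ Lett.} 3 (1996), 693--702.

\bibitem{Roy} H.~L.~Royden, Automorphisms and isometries of Teichm\"uller space, in {\sl Advances in the Theory of Riemann Surfaces}, Ann.\ of Math.\ Studies 66, 1971, 369--383.

\bibitem{Wol} S.~A.~Wolpert, Chern forms and the Riemann tensor for the moduli space of curves, {\sl Invent.\ Math.} 85 (1986), 119--145.

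\end{thebibliography}

\end{document}
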